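\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Mat}{Mat}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Dualizing modules of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Statement of the main result}

Let $\Gamma$ be a group with a finite classifying space, and let $n=\cd\Gamma$ be its cohomological dimension. By the dualizing module of $\Gamma$ we mean the top cohomology group $H^n(\Gamma,\ZZ\Gamma)$; we do not assume that $\Gamma$ is a duality group. This module is infinite cyclic when $\Gamma$ is the fundamental group of a closed aspherical manifold. When $\Gamma$ is a torsion-free hyperbolic group with boundary $\partial\Gamma$, Bestvina and Mess~\cite{BM} have shown that
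\begin{equation}\label{BMformula}
H^{i+1}(\Gamma,\ZZ\Gamma)\cong\check H^i(\partial\Gamma,\ZZ)\quad(i\geq 1),\qquad \dim\partial\Gamma=\cd\Gamma-1.
\end{equation}

Which modules can be dualizing modules? In low degrees there are strong restrictions. By Hopf's theorem on ends, the dimension of $H^1(\Gamma,\FF_2\Gamma)$ is $0$, $1$ or $\infty$. Farrell~\cite{Farrell} proved the same for $H^2(\Gamma,\FF_2\Gamma)$, for every finitely presented group with an element of infinite order. The following three questions test how much of this rigidity is left in higher degrees.

\vspace{1ex}
\noindent{\bf Question I} Is the dimension of $H^i(\Gamma,k\Gamma)$ equal to $0$, $1$ or $\infty$ for every $i$ and every field $k$?

\vspace{1ex}
\noindent{\bf Question II} How can the cohomological dimension $\cd_k\Gamma$ over a field $k$ depend on $k$? In particular, can $\cd_{\FF_p}\Gamma$ be smaller than $\cd_\QQ\Gamma$?

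\vspace{1ex}
\noindent{\bf Question III} (Epstein, see \cite[Q 1.18]{Bestvina}) Is there an algorithm which computes the groups $\check H^i(\partial\Gamma,\ZZ)$ from a presentation of a hyperbolic group $\Gamma$?

\vspace{1ex}
As far as we know, none of them has been answered. The closest earlier results that we are aware of are these:
\begin{enumerate}
\item Bestvina and Mess~\cite{BM} used reflection groups to construct a group with $\cd\Gamma=3$ and $\cd_\QQ\Gamma=2$. Further examples of this kind are due to Dicks and Leary~\cite{DL} and to Dranishnikov~\cite{Dr1}.
\item Davis~\cite{Davis1} calculated $H^*(W,\ZZ W)$ for all finitely generated Coxeter groups $W$. The result is a direct sum of finitely generated abelian groups, so $\cd_{\FF_p}\Gamma\geq\cd_\QQ\Gamma$ for every torsion-free subgroup $\Gamma$ of finite index in $W$.
\item Dranishnikov~\cite{Dr2} constructed Markov compacta whose dimension modulo a given prime is smaller than their rational dimension. They are not obtained as boundaries of groups.
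\item Barrett~\cite{Barrett} gave an algorithm for presenting the \v Cech cohomology of the decomposition spaces of line patterns in free groups, as a step towards Question III.
\end{enumerate}

A dualizing module is always finitely presented, since it is the cokernel of a map between finitely generated projective modules. We show that, up to inflation, there is no other restriction, even for hyperbolic groups of dimension three.

\begin{thm}\label{main}
Let $Q$ be a finitely presented group, and let $M$ be a finitely presented $\ZZ Q$-module. Then there are a finite $3$-dimensional locally $\mathrm{CAT}(-1)$ complex $X$, with fundamental group $\Gamma$, and a surjection $\varphi:\Gamma\rightarrow Q$ with finitely generated kernel, such that
\begin{equation}
H^3(\Gamma,\ZZ\Gamma)\cong M
\end{equation}
as $\Gamma$-modules, where $\Gamma$ acts on $M$ through $\varphi$. The cell complex $X$ can be computed from finite presentations of $Q$ and $M$.
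\end{thm}

Here $X$ is a classifying space for $\Gamma$, and $\Gamma$ is torsion-free and hyperbolic. The theorem has the following consequences for the three questions.

\begin{cor}\label{cor1}
For every integer $r\geq 0$ there is a torsion-free hyperbolic group $\Gamma$ such that $\dim_kH^3(\Gamma,k\Gamma)=r$ for every field $k$.
\end{cor}

\begin{cor}\label{cor2}
Let $\Pi$ be a set of primes. There is a torsion-free hyperbolic group $\Gamma$ with $\cd\Gamma=\cd_\QQ\Gamma=3$ and
\begin{equation}
\cd_{\FF_p}\Gamma=\begin{cases}2&\text{if $p\in\Pi$}\\ 3&\text{if $p\notin\Pi$}\end{cases}
\end{equation}
if and only if $\Pi$ is recursively enumerable. In particular, there is a hyperbolic group which has dimension $3$ over $\QQ$ and dimension $2$ over $\FF_p$ for every prime $p$.
\end{cor}

\begin{cor}\label{cor3}
For each of the properties
\[
\dim\partial\Gamma=2,\qquad \check H^2(\partial\Gamma,\ZZ)=0,\qquad \check H^2(\partial\Gamma,\ZZ)\cong\ZZ,
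\]
there is no algorithm which decides it from a presentation of a torsion-free hyperbolic group $\Gamma$. This remains true if a finite $3$-dimensional classifying space is part of the input.
\end{cor}

By the theorems of Hopf and Farrell, the degree $3$ in Theorem~\ref{main} and Corollary~\ref{cor1} cannot be lowered. The groups $\Gamma\times\ZZ^{n-3}$ realize the same modules in any degree $n>3$, although they are not hyperbolic. Corollary~\ref{cor3} answers Question III negatively, provided that computing a group includes deciding whether it is zero. One can of course write down a presentation of the module $H^3(\Gamma,\ZZ\Gamma)$ from a $3$-dimensional classifying space. Epstein also asks whether one can recognize the boundaries which have the cohomology of a sphere in all degrees at once, and we prove nothing about that.

\paragraph{Notation.} All modules are left modules. If $X$ is a finite aspherical complex with fundamental group $\Gamma$ and universal cover $\tilde X$, we identify $H^*(\Gamma,\ZZ\Gamma)$ with the compactly supported cohomology $H^*_c(\tilde X,\ZZ)$, on which $\Gamma$ acts by deck transformations \cite[VIII.7]{Brown}. A simplicial complex is \emph{flag} if every set of pairwise adjacent vertices spans a simplex, and it has \emph{no squares} if every cycle of length $4$ has a diagonal. Points in different components of a metric complex are at infinite distance.

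\subsection{Strategy}

If $X$ has dimension $3$, then $H^3_c(\tilde X,\ZZ)$ has one generator for each $3$-cell of $\tilde X$ and one relation for each $2$-cell. We take an oriented $3$-dimensional pseudomanifold $P_i$ with boundary for each generator of $M$ and a closed surface for each relation, and we glue the boundary components of the $P_i$ to these surfaces as the relations prescribe. The top cohomology of the resulting universal cover is much too large, because each $P_i$ has too many lifts. We correct this by attaching polygons until every $\pi_1(P_i)$ maps onto the kernel of $\varphi$. The lifts of $P_i$ are then indexed by $Q$. The polygons are not faces of $3$-cells, so they contribute no further relations.

The second step is a version of the construction of Rips~\cite{Rips}. The use of words without repeated two-letter subwords to obtain negative curvature is due to Wise~\cite{Wise}. Rips constructions whose kernel is a quotient of a prescribed group were given by Belegradek and Osin~\cite{BO} and by Arenas~\cite{Arenas}. Our pseudomanifolds are the standard cube complexes attached to right-angled Coxeter groups \cite[Chapter 1]{Davis2}. What we need from them is that their vertex links are connected and have large diameter. Connectedness makes all the cubes of a lift cohomologous, while the large diameter leaves room to attach the polygons without losing negative curvature.

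Section~\ref{local} deals with the links. We construct $X$ in Section~\ref{global} and calculate its cohomology in Section~\ref{cohomology}. The corollaries are obtained in Section~\ref{examples} from particular choices of $M$.

\section{Local Results}\label{local}

\subsection{Curvature criteria}

We use the following three known results.

\begin{prop}\label{criteria}
\begin{enumerate}
\item A finite piecewise hyperbolic polyhedral complex whose vertex links are $\mathrm{CAT}(1)$ is locally $\mathrm{CAT}(-1)$. If it is connected, then it is aspherical and its fundamental group is torsion-free and hyperbolic.
\item A finite piecewise spherical polyhedral complex is $\mathrm{CAT}(1)$ if and only if its vertex links are $\mathrm{CAT}(1)$ and it contains no isometrically embedded circle of length less than $2\pi$.
\item Let $\Lambda$ be a finite flag complex with no squares. If $\ell<\pi/2$ is close enough to $\pi/2$, then the piecewise spherical metric on $\Lambda$ in which all edges have length $\ell$ is $\mathrm{CAT}(1)$.
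\end{enumerate}
\end{prop}
\begin{proof}
For (i) and (ii) see \cite[II.4.1, II.5.2, II.5.4, III.H.1]{BH}. Part (iii) is due to Gromov \cite[4.2.C]{Gromov}; see also \cite[Appendix I.6]{Davis2}.
\end{proof}

\subsection{Books of discs}

For $h\geq 1$, let $D=D_h$ be the following triangulated disc. Its vertices are the pairs $(a,b)$ with $a\in\ZZ/5\ZZ$ and $0\leq b\leq h$, together with an apex $*$. Its triangles are
\[
\{(a,b),(a+1,b),(a+1,b+1)\},\quad \{(a,b),(a,b+1),(a+1,b+1)\}\qquad(b<h)
\]
and $\{(a,h),(a+1,h),*\}$. Thus $D$ is a pentagonal tube which is closed at one end. The vertex $(a,b)$ has \emph{height} $b$, and the apex has height $h+1$. The boundary of $D$ is the pentagon $C$ of height $0$.

A \emph{book} is a complex obtained from finitely many copies of $D$ by identifying each of their boundaries with one pentagon by a simplicial isomorphism.

\begin{lem}\label{nosquares}
A book is flag and has no squares.
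\end{lem}
\begin{proof}
Call the set of vertices of a given height in a given copy of $D$ a level. Each level is a pentagon or an apex, and under adjacency the levels form a tree. A set of pairwise adjacent vertices therefore lies in at most two levels, and it has at most two vertices in each. Two adjacent vertices of a pentagon have exactly one common neighbour in each adjacent level, and they span a triangle with it. Hence the book is flag.

Suppose that $v_1v_2v_3v_4$ is a cycle without diagonals. Two non-adjacent vertices of a pentagon have one common neighbour in that pentagon. The only other possible common neighbour is an apex, which is adjacent to the first one. So opposite vertices of the cycle lie in different levels. Since the levels form a tree, the cycle must then consist of two consecutive vertices in one level and two in an adjacent level. After renumbering, $v_1=(a,b)$, $v_2=(a+1,b)$, and $v_3$, $v_4$ have height $b+1$. As there is no diagonal, $v_4=(a,b+1)$ and $v_3=(a+2,b+1)$. These are not adjacent, which is a contradiction.
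\end{proof}

Give a book the piecewise spherical metric with all edges of length $\ell$, where $\pi/3\leq\ell\leq\pi/2$. Radial projection identifies each triangle with a Euclidean equilateral triangle, and we use it to extend the height function affinely over the triangles. The extension is Lipschitz, with a constant which does not depend on $\ell$, on $h$ or on the book. We can therefore fix, once and for all, an integer $h_0\geq 1$ such that every path along which the height varies by at least $h_0$ has length at least $2\pi$.

From now on we assume that $h\geq 84h_0$. We call the vertices
\begin{equation}
v_t=(0,th_0)\qquad(1\leq t\leq 84)
\end{equation}
of $D$, and their copies in a book, \emph{marked}.

\begin{lem}\label{marked}
In a disjoint union of books, distinct marked vertices are at distance at least $2\pi$.
\end{lem}
\begin{proof}
If they lie in the same copy of $D$, their heights differ by at least $h_0$. Otherwise any path between them passes through height $0$.
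\end{proof}

\subsection{Attaching arcs}

Let $\Lambda_0$ be a finite piecewise spherical $\mathrm{CAT}(1)$ complex. Form $\Lambda$ by adding finitely many isolated vertices to $\Lambda_0$ and then attaching finitely many arcs, each of length at least $2\pi/3$, with their endpoints at vertices. Two vertices of $\Lambda$ are \emph{near} if they are equal, or if both lie in $\Lambda_0$ and their distance in $\Lambda_0$ is less than $2\pi$. Two distinct arcs are \emph{parallel} if their endpoints can be labelled $u,v$ and $u',v'$ so that $u$ is near $u'$ and $v$ is near $v'$.

\begin{lem}\label{arcs}
Suppose that no arc has its two endpoints near each other, and that no two arcs are parallel. Then $\Lambda$ is $\mathrm{CAT}(1)$.
\end{lem}
\begin{proof}
Attaching arcs only adds isolated points to the vertex links, so these remain $\mathrm{CAT}(1)$. Suppose that $\Lambda$ contains an isometrically embedded circle of length less than $2\pi$. It does not lie in $\Lambda_0$, for it would then be isometrically embedded in $\Lambda_0$. So it runs through at least one arc, and by its length through at most two. The rest of the circle consists of single vertices or of paths in $\Lambda_0$ of length less than $2\pi$. If there is one arc, its endpoints are near, and if there are two, they are parallel. Both cases are excluded, so Proposition~\ref{criteria}(ii) applies.
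\end{proof}

\section{Global Construction}\label{global}

\subsection{The building block}

Let $V$ be the vertex set of $D$. A face of the cube $[-1,1]^V$ is given by letting some coordinates vary freely and fixing each of the others at $\pm1$. Let $P$ be the union of the faces whose set of free coordinates is empty or a simplex of $D$. This is a connected $3$-dimensional cube complex, and the link of each of its vertices is $D$.

Call a square of $P$ \emph{interior} if its free coordinates form an edge of $D$ which is not in $C$. An interior square lies in two $3$-cubes, and every other square lies in one. Let $S\subset[-1,1]^C$ be the complex obtained from $C$ in the same way as $P$ was obtained from $D$. It is a closed connected surface. The union of the squares of $P$ which are not interior is
\begin{equation}
\partial P=S\times\{\pm1\}^{V\setminus C}.
\end{equation}
Thus $\partial P$ consists of $m=2^{5h+1}$ disjoint copies of $S$, and each vertex of $P$ lies in exactly one of them. In what follows, ``cube'' means $3$-cube.

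\begin{lem}\label{block}
\begin{enumerate}
\item The cubes of $P$ can be oriented so that each interior square receives opposite orientations from its two cubes. This orients every component of $\partial P$.
\item $S$ has a cubical automorphism which reverses orientation.
\item Any two cubes of the universal cover $\tilde P$ are joined by a sequence of cubes in which consecutive members share an interior square.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Orient $D$, and write $\xi_v$ for the coordinates. If $(u,v,w)$ is a positively oriented triangle, orient a cube with these free coordinates by
\[
\Big(\prod_{t\neq u,v,w}\xi_t\Big)\,d\xi_u\wedge d\xi_v\wedge d\xi_w .
\]
On a face with free coordinates $u,v$ this induces the orientation $(\prod_{t\neq u,v}\xi_t)\,d\xi_u\wedge d\xi_v$. The other triangle on an interior edge contains $u,v$ in the opposite order, so its cube induces the opposite orientation. The boundary of the sum of all cubes is now a cycle in which every square of $\partial P$ has coefficient $\pm1$. It therefore orients $\partial P$.

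(ii) Changing the sign of one coordinate maps a square in which that coordinate is free to itself by a reflection.

(iii) Any two triangles of $D$ are joined by a sequence of triangles meeting in interior edges. This proves the claim for two cubes with a common vertex. The general case follows because $\tilde P$ is connected and every edge lies in a cube.
\end{proof}

Let $p_0=(1,\dots,1)\in P$. For $1\leq\nu\leq 21$, write $(s,t,s',t')=(v_{4\nu-3},v_{4\nu-2},v_{4\nu-1},v_{4\nu})$, and let $\gamma_\nu$ be the edge path which starts at $p_0$ and changes the signs of the coordinates
\[
s,\ t,\ s,\ t,\ s',\ t',\ s',\ t'
\]
in this order. It is a closed path of length $8$. The paths $\gamma_1,\dots,\gamma_{21}$ together use no edge twice, and both ends of each of their edges are marked vertices in the corresponding links.

\subsection{The cube complex}

Fix a finite presentation of $Q$ with generators $x_1,\dots,x_n$. Write a finite presentation of $M$ with generators $a_1,\dots,a_r$ $(r\geq 1)$ and relations
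\begin{equation}\label{relations}
\sum_{k\in K_j}\epsilon_k\,q_k\,a_{i(k)}=0\qquad(j\in J).
\end{equation}
Here the $K_j$ are disjoint non-empty finite sets, $\epsilon_k=\pm1$, and $q_k\in Q$ is given by a word in $x_1,\dots,x_n$. Terms may be repeated. By listing every relation twice, we arrange that each generator occurs in an even number of terms. Choose $h\geq 84h_0$ so large that $m$ exceeds all these numbers. After adding relations of the form $a_i-a_i=0$, we may assume that each generator occurs in exactly $m$ terms.

Take oriented copies $P_1,\dots,P_r$ of $P$, and an oriented copy $S_j$ of $S$ for each $j\in J$. Label the components of $\partial P_i$ as $\partial_k$, where $k$ runs over the $m$ indices with $i(k)=i$. For $k\in K_j$, glue $\partial_k$ to $S_j$ by a cubical isomorphism of degree $\epsilon_k$. This is possible by Lemma~\ref{block}(ii). Finally, identify all the vertices of the resulting complex to one point $o$, and call the quotient $X_0$. We write $\gamma_{i,\nu}$ for the image in $X_0$ of the path $\gamma_\nu$ in $P_i$.

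Since each vertex of $P_i$ lies in exactly one boundary component, the link $\Lambda_0$ of $o$ in $X_0$ is a disjoint union of books, one for each vertex of each $S_j$.

Orient the edges of $X_0$. To each edge $e$ we assign a word $u_e$ in $x_1,\dots,x_n$. If $e$ lies in some $S_j$, then $u_e$ is empty. Otherwise $e$ comes from a unique edge of a unique $P_i$, running from $\partial_k$ to $\partial_{k'}$ say, and we put
\begin{equation}\label{cocycle}
u_e=q_kq_{k'}^{-1}.
\end{equation}
As an equation in $Q$, \eqref{cocycle} also holds for the edges of $\partial P_i$, where $k=k'$. Hence the product of the $u_e^{\pm1}$ along any closed edge path of $P_i$ is trivial in $Q$.

\subsection{The polygons}

Attach to $X_0$ loops at $o$ labelled $x_1,\dots,x_n$ and $z_1,\dots,z_L$, where $L$ is specified below. We call $z_{50},z_{100},z_{150},\dots$ the \emph{spare letters}. Let $X$ be obtained by attaching a polygon along each of the following words.
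\begin{itemize}
\item[(R1)] $z_\nu^{-1}\gamma_{i,\nu}$, for $1\leq i\leq r$ and $1\leq\nu\leq21$.
\item[(R2)] $z_tz_{t+1}z_{t+3}z_{t+6}z_{t+10}z_{t+15}z_{t+21}$, for $1\leq t\leq L-21$.
\item[(R3)] $xz_\nu x^{-1}$ followed by four spare letters, for $x\in\{x_1^{\pm1},\dots,x_n^{\pm1}\}$ and $1\leq\nu\leq21$.
\item[(R4)] One word for each defining relator of $Q$, and one for each word $eu_e^{-1}$ with $e$ an edge of $X_0$. It is obtained by inserting a spare letter after every letter, and then appending spare letters until the length is at least $7$.
\end{itemize}
We require that no spare letter is used more than once in (R3) and (R4) taken together. The number of spare letters needed does not depend on $L$, and we take $L\geq 50$ large enough to provide them. Every polygon has at least $7$ sides. Note that $X$ has been produced from the two presentations by an algorithm; no word problem had to be solved.

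\begin{prop}\label{curvature}
The complex $X$ has a locally $\mathrm{CAT}(-1)$ metric.
\end{prop}
\begin{proof}
Make each cube and each polygon a regular hyperbolic one with edges of length $\varepsilon$. The edges of $\Lambda_0$ then have a common length $\ell<\pi/2$, which tends to $\pi/2$ as $\varepsilon\rightarrow0$. The angles of a polygon tend to those of the Euclidean regular polygon, which are at least $5\pi/7$. By Lemma~\ref{nosquares} and Proposition~\ref{criteria}(iii), we can choose $\varepsilon$ so that $\ell\geq\pi/3$, the complex $\Lambda_0$ is $\mathrm{CAT}(1)$, and all angles of the polygons are at least $2\pi/3$.

The link $\Lambda$ of the only vertex of $X$ consists of $\Lambda_0$, of two new vertices (the \emph{ends}) for each of the loops $x_1,\dots,x_n,z_1,\dots,z_L$, and of one arc for each corner of each polygon. By Proposition~\ref{criteria}(i), it suffices to check the hypotheses of Lemma~\ref{arcs}. A new vertex is near only to itself. The arcs are of four kinds.

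\vspace{1ex}
(a) \emph{Corners of} (R1). Such an arc joins two distinct marked vertices, or a marked vertex and an end of some $z_\nu$ with $\nu\leq21$. Each marked vertex lies on at most one arc of this kind. By Lemma~\ref{marked}, none of these arcs has near endpoints, and no two of them are parallel.

(b) \emph{Corners of} (R2). Such an arc joins the terminal end of $z_a$ to the initial end of $z_b$, where $b-a\in\{1,2,3,4,5,6,-21\}$. The difference $b-a$ determines the position of the corner in the word, and $a$ then determines $t$. So the arc is determined by its endpoints.

(c) \emph{The two corners of} (R3) \emph{next to $z_\nu$}. These join the terminal end of $x$ to the two ends of $z_\nu$. Again the arc is determined by its endpoints.

(d) \emph{The remaining corners of} (R3), \emph{and the corners of} (R4). Such an arc has an endpoint $u$ which is an end of a spare letter. Its other endpoint lies in $\Lambda_0$, or is an end of one of $x_1,\dots,x_n$, or is an end of a different spare letter.

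\vspace{1ex}
An arc of kind (b), (c) or (d) has distinct endpoints, at least one of them new, so its endpoints are not near. Two arcs of different kinds among (a), (b), (c) are not parallel: of these, exactly the arcs of kind (a) meet $\Lambda_0$, and exactly the arcs of kind (c) meet an end of one of $x_1,\dots,x_n$. Finally, an arc which is parallel to an arc of kind (d) must share the endpoint $u$. Every other arc at $u$ is of kind (b), and it leads to an end of a letter $z_b$ which is not spare. That end is not near any of the endpoints listed in (d). So no two arcs are parallel.
\end{proof}

\subsection{The fundamental group}

Put $\Gamma=\pi_1(X,o)$, and let $N$ be the subgroup generated by $z_1,\dots,z_{21}$.

\begin{prop}\label{kernel}
There is a surjection $\varphi:\Gamma\rightarrow Q$ which sends each of $x_1,\dots,x_n$ to the generator of the same name, each $z_t$ to $1$, and each edge $e$ of $X_0$ to $u_e$. Its kernel is $N$.
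\end{prop}
\begin{proof}
The boundaries of the squares of $X_0$ and the paths $\gamma_{i,\nu}$ come from closed paths in the $P_i$, so they are sent to $1$ by the remark after \eqref{cocycle}. It follows that all the words (R1)--(R4) are sent to $1$. Hence $\varphi$ is well defined, and it is clearly surjective.

By (R2) and induction, $N$ contains every $z_t$. By (R3), $xNx^{-1}\subset N$ for all $x\in\{x_1^{\pm1},\dots,x_n^{\pm1}\}$. Each edge $e$ of $X_0$ occurs exactly once in its word (R4), so $\Gamma$ is generated by $N$ and $x_1,\dots,x_n$. Thus $N$ is normal. By (R4), the generators $x_1,\dots,x_n$ of $\Gamma/N$ satisfy the defining relations of $Q$. So the map $\Gamma/N\rightarrow Q$ has an inverse.
\end{proof}

\section{Calculation of the Dualizing Module}\label{cohomology}

We keep the notation of Section~\ref{global}, and we put $H=H^3_c(\tilde X,\ZZ)$. By Proposition~\ref{curvature}, $X$ is aspherical, so $H=H^3(\Gamma,\ZZ\Gamma)$. In view of Proposition~\ref{kernel}, the following statement completes the proof of Theorem~\ref{main}.

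\begin{prop}\label{iso}
The $\Gamma$-modules $H$ and $M$ are isomorphic.
\end{prop}

We first describe $H$ by generators and relations. Each cube $\tau$ of $\tilde X$ lies over a cube of a unique $P_i$, from which it inherits an orientation; we say that $\tau$ has \emph{type} $i$. The abelian group $H$ is generated by the classes $[\tau]$ of the cochains dual to the cubes, and the relations are the coboundaries of the cochains dual to the $2$-cells. A polygon is not a face of any cube and gives no relation. An interior square gives, by Lemma~\ref{block}(i), the relation
\begin{equation}\label{rel1}
[\tau]=[\tau']
\end{equation}
between its two cubes. A square over $S_j$ is a face of one cube $\tau_k$ for each $k\in K_j$, which has type $i(k)$ and is attached along $\partial_k$. It gives the relation
\begin{equation}\label{rel2}
\sum_{k\in K_j}\epsilon_k[\tau_k]=0.
\end{equation}

Identify the vertices of $\tilde X$ with the elements of $\Gamma$. Suppose that a corner of a cube $\tau$ of type $i$ is at the vertex $g\in\Gamma$, and that the corresponding vertex of $P_i$ lies in $\partial_k$. Define
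\begin{equation}\label{label}
\lambda(\tau)=\varphi(g)\,q_k\in Q.
\end{equation}
By \eqref{cocycle}, adjacent corners give the same value, so $\lambda(\tau)$ does not depend on the corner. Cubes which share an interior square have the same value of $\lambda$, and $\lambda(g\tau)=\varphi(g)\lambda(\tau)$ for all $g\in\Gamma$.

\begin{lem}\label{trivial}
The group $N$ acts trivially on $H$. There are elements $b_1,\dots,b_r\in H$ such that $[\tau]=\lambda(\tau)b_i$ for every cube $\tau$ of type $i$.
\end{lem}
\begin{proof}
Choose a vertex of $\tilde P_i$ over $p_0$, and let $f_i:\tilde P_i\rightarrow\tilde X$ be the lift of $P_i\rightarrow X$ which sends it to the vertex $1$. By Lemma~\ref{block}(iii) and \eqref{rel1}, all the cubes in the image of $f_i$ have the same class $c_i\in H$ and the same value $\lambda_i$ of $\lambda$. Every cube of type $i$ is a $\Gamma$-translate of one of these, so $c_1,\dots,c_r$ generate $H$ as a $\Gamma$-module.

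The image of $f_i$ is invariant under the image of $\pi_1(P_i,p_0)$ in $\Gamma$. By (R1), this subgroup contains $z_1,\dots,z_{21}$. Hence $N$ fixes $c_i$. Since $N$ is normal, it also fixes every translate of $c_i$, so it acts trivially on $H$. Thus $H$ is a $Q$-module, and we put $b_i=\lambda_i^{-1}c_i$. If $\tau$ is the translate by $g$ of a cube in the image of $f_i$, then $\lambda(\tau)=\varphi(g)\lambda_i$ and $[\tau]=\varphi(g)c_i=\lambda(\tau)b_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{iso}]
Consider a square over $S_j$ with a corner at $g$. By \eqref{label}, its cubes satisfy
\begin{equation}\label{labels}
\lambda(\tau_k)=\varphi(g)q_k\qquad(k\in K_j).
\end{equation}
Send each cube $\tau$ of type $i$ to $\lambda(\tau)a_i\in M$. This respects \eqref{rel1}. By \eqref{labels}, it sends the left side of \eqref{rel2} to $\varphi(g)$ times the left side of \eqref{relations}, which is zero. We obtain a $\Gamma$-homomorphism $H\rightarrow M$, and it sends $b_i$ to $a_i$.

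Conversely, \eqref{rel2}, \eqref{labels} and Lemma~\ref{trivial} show that $\sum_{k\in K_j}\epsilon_kq_kb_{i(k)}=0$ for every $j$. So there is a homomorphism $M\rightarrow H$ which sends $a_i$ to $b_i$. Since the $a_i$ generate $M$ and the $b_i$ generate $H$, the two maps are inverse to each other.
\end{proof}

\section{Examples}\label{examples}

Let $\Gamma$ be any torsion-free hyperbolic group with $\cd\Gamma\leq3$, and put $M=H^3(\Gamma,\ZZ\Gamma)$. The trivial module has a resolution of length $3$ by finitely generated projective modules. It follows that $M$ is finitely presented, and that
\begin{equation}\label{basechange}
H^3(\Gamma,k\Gamma)\cong M\otimes k
\end{equation}
for every field $k$. Also, for $k$ a field or $\ZZ$, the dimension $\cd_k\Gamma$ is the largest $i$ with $H^i(\Gamma,k\Gamma)\neq0$ (cf.~\cite[VIII.6.7]{Brown}). A torsion-free group with $\cd_k\Gamma\leq1$ is free, by Dunwoody's theorem~\cite{Dunwoody}. Hence, if $M\neq0$, then $\cd\Gamma=3$ and
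\begin{equation}\label{cdk}
\cd_k\Gamma=\begin{cases}2&\text{if $M\otimes k=0$}\\ 3&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Modules of finite rank}

Corollary~\ref{cor1} follows from \eqref{basechange} and Theorem~\ref{main} with $Q=1$ and $M=\ZZ^r$. In the same way, every finitely generated abelian group is isomorphic to $\check H^2(\partial\Gamma,\ZZ)$ for some hyperbolic group $\Gamma$.

The action on a module of finite rank need not factor through a finite group. Take $Q=\langle t\rangle$ infinite cyclic and $M=\ZZ Q/(t-2)=\ZZ[1/2]$. Then $H^3(\Gamma,\QQ\Gamma)$ is a line on which $\Gamma$ acts by a character of infinite order. For this group, $\cd_{\FF_2}\Gamma=2$ and $\cd_\QQ\Gamma=3$.

\subsection{Dependence on the characteristic}

The letters $a,b,c,d,t$ are given new meanings in this subsection. Rings are associative and have a unit.

\begin{lem}\label{ring}
Let $\Pi$ be a recursively enumerable set of primes. There is a finitely presented ring $R$ such that $R\otimes\QQ\neq0$, and such that $R\otimes\FF_p=0$ if and only if $p\in\Pi$.
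\end{lem}
\begin{proof}
Write $b_n=a^{-n}ba^n$ and $d_n=c^{-n}dc^n$. The group
\[
\langle a,b,c,d\mid b_p=d_p\ (p\in\Pi)\rangle
\]
is an amalgam of two free groups. It is torsion-free, and $b_n\neq d_n$ for $n\notin\Pi$. It is finitely generated and recursively presented, so by Higman's theorem~\cite{Higman} it embeds in a finitely presented group $G$.

Let $R$ be obtained from $\ZZ G$ by adjoining non-commuting generators $t,t',y,y',w,w',B,B',T$, subject to the relations that $a$ and $c$ commute with $y$ and $w$, and
\begin{gather*}
y'y=1,\qquad w'w=1,\qquad ty=y(t+1),\qquad tw=0,\\
By=ya^{-1}Ba,\qquad Bw=wb,\qquad B'y=yc^{-1}B'c,\qquad B'w=wd,\\
t't+T(B-B')=1.
\end{gather*}
Induction gives $ty^n=y^n(t+n)$, $By^n=y^na^{-n}Ba^n$ and $B'y^n=y^nc^{-n}B'c^n$. Hence
\[
ty^nw=ny^nw,\qquad (B-B')y^nw=y^nw(b_n-d_n)\qquad(n\geq0).
\]
Let $p\in\Pi$. Multiplying the last relation by $y^pw$ on the right and by $w'(y')^p$ on the left, we find that $p\,w'(y')^pt'y^pw=1$. So $R\otimes\FF_p=0$.

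Now let $k=\QQ$, or $k=\FF_p$ with $p\notin\Pi$. It remains to find a non-zero $R\otimes k$-module. Let $W=\bigoplus_{n\geq0}W_n$, where each $W_n$ is a copy of the free $kG$-module of countably infinite rank. Let $y$ map $W_n$ identically to $W_{n+1}$, and let $w$ be a $G$-isomorphism of $W$ onto $W_0$. Let $y'$ and $w'$ be left inverses of these maps. On $W_n$, let $t$, $B$ and $B'$ act as $n$, $b_n$ and $d_n$. All the relations except the last are then satisfied.

If $n\neq0$ in $k$, put $t'=1/n$ and $T=0$ on $W_n$. If $n=0$ in $k$, then $n\notin\Pi$. So $b_n^{-1}d_n$ has infinite order, and $b_n-d_n$ is injective on the free module $W_n$. In this case let $T$ act on $W_n$ as a $k$-linear left inverse of $b_n-d_n$, and put $t'=0$. The last relation now holds as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Suppose that $\Pi$ is recursively enumerable, and let $R$ be as in Lemma~\ref{ring}. The ring $M=\Mat_2(R)=\Mat_2(\ZZ)\otimes R$ is finitely presented, and it is generated by finitely many elementary matrices, which are units. So $M=\ZZ F/I$, where $F$ is a free group of finite rank and $I$ is finitely generated as a two-sided ideal.

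Let $Q=F\times F$ act on $\ZZ F$ by $(f,g)u=fug^{-1}$. Then $\ZZ F$ is the permutation module on the cosets of the diagonal subgroup. That subgroup is finitely generated, so $\ZZ F$ is a finitely presented $\ZZ Q$-module. The submodule $I$ is finitely generated, so $M$ is finitely presented too. By \eqref{cdk}, the group given by Theorem~\ref{main} has the required dimensions.

Conversely, let $\Gamma$ be as in the corollary, and fix a finite presentation of $M=H^3(\Gamma,\ZZ\Gamma)$. By \eqref{cdk}, a prime $p$ lies in $\Pi$ if and only if each generator is a $\ZZ\Gamma$-linear combination of the relations and of $p$ times the generators. Since $\Gamma$ is finitely presented, all identities of this form can be enumerated. So $\Pi$ is recursively enumerable.
\end{proof}

\subsection{Undecidability}

\begin{proof}[Proof of Corollary~\ref{cor3}]
By the theorem of Adian and Rabin, no algorithm decides whether a finitely presented group $Q$ is trivial \cite[IV.4]{LS}. Given a presentation of $Q$, let $M$ be the augmentation ideal of $\ZZ Q$. It is generated by $x_1-1,\dots,x_n-1$, with defining relations given by the Fox derivatives of the relators of $Q$, and it is zero if and only if $Q$ is trivial. Theorem~\ref{main} computes from these data a complex $X$, and hence a presentation of $\Gamma$. By \eqref{BMformula},
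\[
Q=1\iff\check H^2(\partial\Gamma,\ZZ)=0\iff\dim\partial\Gamma\neq2 .
\]
If we take $M=\ZZ Q$ instead, then $Q=1$ if and only if $\check H^2(\partial\Gamma,\ZZ)\cong\ZZ$. An algorithm for any of the three properties would therefore decide whether $Q$ is trivial.
\end{proof}

\end{document}
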